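\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title{Counting curves in families of symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cnums}{{\mathbf C}}
\newcommand{\rnums}{{\mathbf R}}
\newcommand{\znums}{{\mathbf Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Eul}{\operatorname{Eul}}
\newcommand{\Obs}{\operatorname{Obs}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\coker}{\operatorname{coker}}
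\newcommand{\pf}{{\sc Proof: }}

\begin{document}

\begin{abstract}
Let $\X\to P$ be a family of closed symplectic four-manifolds. We prove
that Taubes's equality $\SW=\Gr$ holds for the family, over the integers,
whenever the curves to be counted are embedded and their components have
non-negative index. For a polarized family this covers all large multiples
of the polarization, and it gives a formula for the number of curves as a
characteristic number.

Bryan and Leung counted curves on Abelian and $K3$ surfaces with a compact
$2p_g$-dimensional family of almost K\"ahler structures, only one member
of which carries curves in the given class. They left open which other
surfaces can be treated in this way. We show that any such family counts
nodal curves with a multiplicity equal, up to sign, to its winding number.
When $p_g>0$, the winding number is zero unless the surface is Abelian or
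$K3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec: intro}

Let $\X\to P$ be a smooth bundle of closed connected four-manifolds over a
closed connected oriented manifold, with an almost K\"ahler structure
$(\omega_p,J_p)$ on each fiber $X_p$. Let $L$ be a complex line bundle on
$\X$, with Chern class $e$ on the fibers. We write $K$ for the fiberwise
canonical bundle and for its class, and we put
$$
d=d(e)=\tfrac12(e\cdot e-K\cdot e).
$$
Let $x_1,\dots,x_n$ be sections of $\X$, where $n\ge1$ and
$\dim_{\rnums}P=2(n-d)$. One then expects finitely many curves of class
$e$ to lie in a fiber $X_p$ and pass through $x_1(p),\dots,x_n(p)$.
(Incidence with loops is included, since we may multiply $P$ by a torus.)
Two integers go with this problem: the signed number $\Gr$ of these
curves, and the Seiberg-Witten invariant $\SW$ of the family in the chamber
of the symplectic forms. Our main theorem compares and computes them.

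By a {\em cycle} we mean a finite sum $\sum m_jC_j$ of distinct irreducible
pseudo-holomorphic curves with positive integer coefficients. It need not
be connected. It is {\em embedded} if all $m_j=1$ and the $C_j$ are smooth
and disjoint. We call the family {\em admissible} if every cycle of class
$e$ in a fiber that passes through the $n$ points is embedded and has
$d(C_j)\ge0$ for all $j$.

Let $H^+_0\to P$ be the bundle of self-dual harmonic forms orthogonal to
$\omega_p$. Let $\pic\to P$ be the bundle of tori that parametrizes
connections on $L|_{X_p}$ with harmonic curvature, up to gauge. Let $\LL$
be a universal line bundle on $\X\times_P\pic$, and let $V\in K^0(\pic)$
be the index of the canonical Dirac operators twisted by $\LL$.

\begin{thm}[Main theorem]\label{thm: main}
\begin{enumerate}
\item Every admissible family satisfies $\Gr=\SW$.
\item Suppose that $H$ is a line bundle on $\X$ whose Chern class
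restricts to $[\omega_p]$ on each fiber. Let $M$ be any line bundle on
$\X$ and let $L=H^k\otimes M$. If $k$ is sufficiently large, then the
family is admissible after a small generic perturbation of $J$ and the
$x_i$, and
\begin{equation}\label{eqn: main}
\Gr=\pm\int_{\pic}\Eul(H^+_0)\;
c_\ell\big(\LL_{x_1}\oplus\dots\oplus\LL_{x_n}-V\big),
\end{equation}
where $\ell=\frac12(\dim P+b_1-b^++1)$.
\end{enumerate}
\end{thm}

For a family of projective surfaces, $V$ is the bundle of sections and
$H_0^+$ is $H^{0,2}$. The Chern class in Equation \ref{eqn: main} is then
the Porteous class of the line bundles having a section that vanishes at
all the points. The theorem says that the resulting formula remains true
with no integrability at all. For example, if $b_1=0$ and $\dim P=b^+-1$,
the number of curves is, up to sign, the Euler number of $H_0^+$.

Our motivation is a question of Bryan and Leung. The ordinary
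Gromov-Witten invariants of a surface with $p_g>0$ do not count the curves
in an ample linear system, because the virtual dimension is too small by
$p_g$. In \cite{BL-abelian} they proposed to use a compact family of almost
K\"ahler structures of real dimension $2p_g$ in which only the original
structure has curves in the given class. On Abelian and $K3$ surfaces the
twistor sphere is such a family, and with it they proved the quasi-modular
formulas of \cite{BL-abelian} and \cite{BL-K3}. They left open when such a
family exists in general \cite[Section 1]{BL-abelian}.

To state the answer, let $T$ be a closed connected oriented manifold of
dimension $b^+-1>0$ that parametrizes symplectic forms $\omega_t$ on a
fixed four-manifold $X$. The cone of classes of positive square in
$H^2(X;\rnums)$ has the homotopy type of $S^{b^+-1}$. The degree of
$t\mapsto[\omega_t]$ is called the {\em winding number} $w(T)$.

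Now let $X$ be a smooth projective surface with $p_g>0$. Let $L$ be a line
bundle such that $L$ and $L-K$ are ample and $|L|$ contains a smooth
curve. Suppose that $T$ parametrizes almost K\"ahler structures, and that
$t_0\in T$ is a K\"ahler structure for the given complex structure. We say
that $T$ {\em isolates} $L$ if no member other than $t_0$ carries a cycle
of class $e=c_1(L)$. A nodal curve $C$ has {\em independent nodes} if the
nodes impose independent conditions on $H^0(C,\mathcal O_C(C))$. Smooth
curves are included.

\begin{thm}\label{thm: isolating}
Suppose that $T$ isolates $L$.
\begin{enumerate}
\item Let $C$ be an irreducible nodal curve of class $e$ and geometric
genus $g$, with independent nodes. The virtual cycle of the space
$\M_{g,e}(X,T)$ of stable maps for the family has multiplicity $\pm w(T)$
at the normalization of $C$. The sign does not depend on $C$ or $g$.
\item If $w(T)\ne0$, then $X$ is an Abelian or a $K3$ surface.
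\end{enumerate}
\end{thm}

The twistor sphere isolates $L$ and has winding number $\pm1$. So when
$p_g>0$, a compact family of the kind proposed in \cite{BL-abelian} can
count the curves on $X$ exactly when $X$ is Abelian or $K3$. A single
blowup already destroys this property. On those two kinds of surfaces,
every isolating family counts nodal curves as the twistor sphere does, up
to the factor $\pm w(T)$.

Part (2) is a case of a statement that does not mention curves.

\begin{thm}\label{thm: winding}
Let $X$ be a closed connected four-manifold with $b^+>1$ that has a family
of symplectic forms with $w(T)\neq0$. Then $X$ is obtained by blowing up a
symplectic manifold with $K=0$. If $b_1=0$, or if one of the forms is
K\"ahler, then $K=0$ on $X$ itself.
\end{thm}

In particular a simply connected $X$ with such a family is homeomorphic to
a $K3$ surface, by \cite{MSz} and \cite{Fr}. Liu has conjectured, for the
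spheres of forms that he calls hyper-winding, that it is even
diffeomorphic to one \cite[Conjecture 2.1]{Liu}.

When $P$ is a point, Theorem \ref{thm: main}(1) is due to Taubes
\cite{Ta-SWGr,Ta-GrSW,Ta-equal}. Li and Liu developed the Seiberg-Witten
invariants of families, introduced winding families, and proved a wall
crossing formula \cite{LL}. They discuss the conjecture that Taubes's
equality extends to families, and they announce it for a restricted class
that includes the winding families of the four-torus and of primary
Kodaira surfaces. We do not know of a published proof of it for any general
class of non-K\"ahler families. Applications such as \cite{Kr} and
\cite{Sm} rely on vanishing theorems and on computations for K\"ahler
fibers. The dimension problem has also been treated without compact
families: Lee uses a non-compact family indexed by $H^{2,0}$ \cite{Lee},
and Kool and Thomas use a reduced obstruction theory \cite{KT}.

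We do not repeat Taubes's gluing construction with parameters. Near a
curve $C$, the choices of structure and points for which $C$ survives form
a submanifold of codimension $2(n-d)$. Both counts are linking numbers with
this submanifold, so it is enough to compare them on a single transversal.
We choose the transversal in which the almost K\"ahler structure is fixed
and $n-d$ of the points move off the curve. On it, the comparison follows
from Taubes's theorem for a single manifold.

This falls short of the full conjecture in \cite{LL}. The method says
nothing about cycles with multiple components or with components of
negative index. We count nodal curves only in the setting of Theorem
\ref{thm: isolating}, and as the answer there is negative, it leads to no
new generating functions.

Section \ref{sec: SW} collects the results from gauge theory that we use.
In Section \ref{sec: Gr} we define $\Gr$ and reduce Theorem
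\ref{thm: main}(1) to a local statement, Proposition \ref{prop: local}. In
Section \ref{sec: computing} we compute the invariants and prove the
remaining assertions. The appendix contains the proof of Proposition
\ref{prop: local}.

\section{Seiberg-Witten invariants for families}\label{sec: SW}

We follow \cite[Section 2]{LL}. The bundle $L$ determines a fiberwise
spin$^c$ structure with positive spinors $L\oplus(L\otimes K^{-1})$. For a
unitary connection $A$ on $L|_{X_p}$, a spinor $(\alpha,\beta)$, and
$r>0$, Taubes's form of the Seiberg-Witten equations is
\begin{equation}\label{eqn: SW}
\begin{gathered}
D_A(\alpha,\beta)=0,\\
F_A^+=-\frac{ir}{8}\big(1-|\alpha|^2+|\beta|^2\big)\omega_p
+\frac r4\big(\alpha\beta^*-\alpha^*\beta\big).
\end{gathered}
\end{equation}
There are no reducible solutions when $r$ is large. The fibers of $L$
along $x_i$ descend to a line bundle $\mathbf L_i$ on the space of
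irreducible configurations modulo gauge, and $\alpha(x_i(p))$ is a section
of it. We add the constraints
\begin{equation}\label{eqn: constraints}
\alpha(x_i(p))=0,\qquad i=1,\dots,n.
\end{equation}

With $p$ allowed to vary, Equations \ref{eqn: SW} and
\ref{eqn: constraints} define a Fredholm section of index
$\dim P+2d-2n=0$ with compact zero set. Its determinant line is oriented
by $P$ and the symplectic forms. The invariant $\SW$ is its Euler number
for large $r$. The section also has an Euler number on any open set with no
zeros on its boundary. These local Euler numbers are additive, and they are
unchanged by homotopies during which no zero meets the boundary.

We need two theorems of Taubes. The first is his compactness theorem.

\begin{thm}[{\cite[Theorem 1.3 and Sections 5--6]{Ta-SWGr}}]
\label{thm: compactness}
Let $(\omega_k,J_k)$ be almost K\"ahler structures on a closed
four-manifold that converge smoothly to $(\omega,J)$. Let
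$(A_k,\alpha_k,\beta_k)$ solve Equation \ref{eqn: SW} for $(\omega_k,J_k)$
with $r=r_k\to\infty$. After passing to a subsequence, there is a
$J$-holomorphic cycle $Z$ of class $e$, possibly empty, such that:
\begin{enumerate}
\item the forms $\frac{i}{2\pi}F_{A_k}$ are bounded in $L^1$ and converge
to $Z$ as currents;
\item the sets $\alpha_k^{-1}(0)$ converge to the support of $Z$ in the
Hausdorff sense;
\item if $\Delta$ is an oriented disc whose boundary misses $Z$, then
$\alpha_k$ has degree $\Delta\cdot Z$ on $\partial\Delta$ for large $k$.
\end{enumerate}
\end{thm}

Taubes writes the proof for a constant sequence $(\omega_k,J_k)$. The
constants in his estimates are controlled by finitely many derivatives of
the almost K\"ahler structure, so the proof applies to convergent
sequences. This uniform version is the usual one in the theory of
families; compare \cite[Section 1]{LL}.

We measure the distance between currents in the Sobolev space $L^2_{-3}$.
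For currents of bounded mass, convergence in this norm is the same as weak
convergence. We say that a solution is {\em within $\epsilon$} of a cycle
$Z$ if $\|\frac i{2\pi}F_A-Z\|\le\epsilon$.

Let $C$ be an embedded cycle of class $e$ with normal bundle $N$. Its
deformations are governed by a real-linear Cauchy-Riemann operator $D_C$
on $N$. Given points $x_1,\dots,x_k$ on $C$, we set
\begin{align*}
\D_k:\Gamma(N)&\longrightarrow
\Omega^{0,1}(N)\oplus N_{x_1}\oplus\dots\oplus N_{x_k},\\
s&\longmapsto\big(D_Cs,\,s(x_1),\dots,s(x_k)\big).
\end{align*}
On H\"older spaces this operator is Fredholm of index $2(d-k)$. The
straight line from $\D_k$ to its complex-linear part orients its
determinant line. If $\D_k$ is injective, this orients $\coker\D_k$. If
$\D_k$ is invertible, the orientation is just a sign, $\sgn\D_k$. This is
the sign with which Taubes counts $C$.

Taubes proves his equality one curve at a time. For embedded cycles the
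statement is the following.

\begin{thm}[\cite{Ta-GrSW}, \cite{Ta-equal}]\label{thm: Taubes local}
Fix a closed symplectic four-manifold $(X,\omega)$ and a class $e$ with
$d\ge0$. Assume that $e\cdot E\ge-1$ for every embedded symplectic sphere
$E$ of square $-1$. The following holds for a residual set of choices of a
compatible $J$ and points $x_1,\dots,x_d$.

Let $C$ be an embedded cycle of class $e$ through the points. Then $\D_d$
is invertible. If $\epsilon$ is small and $r$ is sufficiently large, there
is exactly one gauge class of solutions of Equation \ref{eqn: SW} within
$\epsilon$ of $C$ with $\alpha(x_1)=\dots=\alpha(x_d)=0$. It is cut out
transversely, and its sign is $\sgn\D_d$.
\end{thm}

We also need to change chambers. A chamber is a homotopy class of nowhere
zero sections $\phi$ of the bundle $H^+\to P$ of self-dual harmonic forms.
The invariant $\SW^\phi$ is the integral of
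$c_1(\mathbf L_1)\cdots c_1(\mathbf L_n)$ over the moduli space, for any
generic family of metrics and perturbations in that chamber. Thus
$\SW=\SW^\omega$. Two chambers have a primary difference class
$\Obs(\phi,\psi)\in H^{b^+-1}(P)$, with coefficients twisted by the
orientations of $H^+$. It is dual to the projection to $P$ of the zero set
of a generic homotopy of sections from $\phi$ to $\psi$.

\begin{thm}[\cite{LL}, \cite{BK}]\label{thm: wall}
With $\ell=\frac12(\dim P+b_1-b^++1)$,
$$
\SW^\phi-\SW^\psi=\pm\int_{\pic}\Obs(\phi,\psi)\;
c_\ell\big(\LL_{x_1}\oplus\dots\oplus\LL_{x_n}-V\big).
$$
\end{thm}

In \cite{BK} the formula is stated for powers of the hyperplane class $h$.
It says that the push-forward of $h^j$ to $\pic$ jumps by
$\Obs(\phi,\psi)\,c_{j-\chi+1}(-V)$, where $\chi=d+\frac12(1-b_1+b^+)$ is
the rank of $V$. The form above follows by substituting
$c_1(\mathbf L_i)=h+c_1(\LL_{x_i})$, since $n-\chi+1=\ell$.

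\begin{lemma}\label{lem: opposite}
If $(K-e)\cdot[\omega_p]<0$ for all $p$, then there are data in the
chamber $-\omega$ for which the equations have no solutions. In particular
$\SW^{-\omega}=0$.
\end{lemma}
\pf Charge conjugation turns Equation \ref{eqn: SW} for $K\otimes L^{-1}$
into equations for $L$ in the chamber $-\omega$. A cycle cannot have
negative area, so by Theorem \ref{thm: compactness} there are no solutions
for large $r$. \qed

\section{Admissible families and the definition of $\Gr$}\label{sec: Gr}

Let $\Z$ be the set of pairs $(p,Z)$ in which $Z$ is a cycle of class $e$
in $X_p$ through all the points $x_i(p)$. By Gromov compactness for
currents, $\Z$ is compact. We first check that cycles near an embedded
cycle are themselves embedded.

\begin{lemma}\label{lem: graphs}
Let $(\omega_k,J_k)$ converge smoothly to $(\omega,J)$, and let $Z_k$ be
$J_k$-holomorphic cycles of class $e$ that converge as currents to an
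embedded cycle $C$. For large $k$, the cycle $Z_k$ is the graph of a
section of the normal bundle of $C$, and these sections tend smoothly to
zero.
\end{lemma}
\pf The cycle $Z_k$ is calibrated by $\omega_k$. It is therefore area
minimizing, and its area measure is $f\mapsto\int_{Z_k}f\omega_k$. These
measures converge to the area measure of $C$, which has multiplicity one.
The lemma now follows from the monotonicity formula, Allard's regularity
theorem \cite{Al}, and elliptic regularity. \qed

Suppose that the family is admissible. By the lemma and compactness, it
stays admissible under small changes of $J$ and the $x_i$. Near a point
$(p,C)$, the set $\Z$ is cut out by two conditions on a pair
$(p',s)\in P\times\Gamma(N)$: the graph of $s$ is $J_{p'}$-holomorphic,
and it contains the points $x_i(p')$. This is a Fredholm system of index
zero, and its derivative in $s$ is $\D_n$.

We call $(p,C)$ {\em regular} if the full derivative is invertible. This
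means that $\D_n$ is injective and that the induced map
$T_pP\to\coker\D_n$ is an isomorphism. Both spaces are oriented, so a
regular point has a sign $\sigma(p,C)$. Since the curves are embedded, the
usual Sard-Smale argument \cite[Chapter 3]{MS} shows that a small generic
perturbation of $J$ and the $x_i$ makes every point of $\Z$ regular.

\begin{definition}\label{def: Gr}
For an admissible family, $\Gr$ is the Euler number of this Fredholm
system. That is, after a small generic perturbation,
$$
\Gr=\sum_{(p,C)\in\Z}\sigma(p,C).
$$
\end{definition}

A regular point also has a Seiberg-Witten multiplicity. Trivialize $\X$
and $L$ over a small closed ball $B$ about $p$. By Lemma \ref{lem: graphs}
and the inverse function theorem, we can choose $B$ and $\epsilon$ so that
$(p,C)$ is the only point $(p',Z)$ of $\Z$ with $p'\in B$ and
$\|Z-C\|\le\epsilon$. Consider the solutions of Equations \ref{eqn: SW}
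and \ref{eqn: constraints} that lie over $B$ and are within $\epsilon$ of
$C$. By parts (1) and (2) of Theorem \ref{thm: compactness}, any sequence
of them with $r\to\infty$ converges to $(p,C)$. So for large $r$ none of
them is on the boundary of this region, and the region has an Euler number
$\nu(p,C)$. For the same reason, $\nu(p,C)$ does not depend on $B$, on
$\epsilon$, or on the large number $r$. Both $\sigma$ and $\nu$ depend
only on the germ of the family at $p$.

\begin{prop}\label{prop: local}
If $(p,C)$ is regular and $d(C_j)\ge0$ for each component $C_j$ of $C$,
then $\nu(p,C)=\sigma(p,C)$.
\end{prop}

The proof is given in the appendix.

\medskip
{\sc Proof of Theorem \ref{thm: main}(1):}
Perturb $J$ and the $x_i$ so that $\Z$ consists of finitely many regular
points. This does not change $\SW$. By Theorem \ref{thm: compactness}, for
large $r$ every solution of Equations \ref{eqn: SW} and
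\ref{eqn: constraints} lies in the region attached to one of these points.
We may take the regions to be disjoint. Then
$\SW=\sum\nu(p,C)=\sum\sigma(p,C)=\Gr$. \qed

\medskip
We end the section by showing that polarized families are admissible.

\begin{lemma}\label{lem: polarized}
In the situation of Theorem \ref{thm: main}(2), if $k$ is sufficiently
large then the family is admissible after a small generic perturbation of
$J$ and the $x_i$.
\end{lemma}
\pf Represent $c_1(K)$ and $c_1(M)$ by closed forms on $\X$. These forms
are bounded, so there is a constant $c$ with
$2|K\cdot C|+|M\cdot C|\le c\,H\cdot C$ for every curve $C$ in every
fiber. The same constant works for all nearby compatible $J$. Since
$H\cdot C\ge1$, for $k\ge c+3$ we have
\begin{equation}\label{eqn: positive}
(e-2K)\cdot C\ge3\qquad\text{and}\qquad(e-K)\cdot C\ge0 .
\end{equation}

Let $Z=\sum m_jC_j$ be a cycle through the points, and let $\delta_j\ge0$
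be the difference between the arithmetic and geometric genus of $C_j$. The
$C_j$ are distinct simple curves. So for generic $J$ and $x_i$, the tuples
$(p,C_1,C_2,\dots)$ of these classes and genera, with a preimage chosen
for each point $x_i(p)$, form a manifold of real dimension
$$
\dim P+2\sum_j\big(d(C_j)-\delta_j\big)-2n
=2\Big(\sum_j d(C_j)-d(e)-\sum_j\delta_j\Big).
$$
This number must be non-negative.

Put $R=\sum C_j$. From $d(a+b)=d(a)+d(b)+a\cdot b$ we obtain
$$
d(e)-\sum_j d(C_j)=\sum_{i<j}C_i\cdot C_j
+\frac12\sum_j(m_j-1)\,C_j\cdot(e+R-K).
$$
Positivity of intersections and the adjunction inequality give
$C_j\cdot R\ge C_j^2\ge-2-K\cdot C_j$. By Equation \ref{eqn: positive},
it follows that $C_j\cdot(e+R-K)\ge1$. Hence the dimension can be
non-negative only if all $m_j=1$, all $\delta_j=0$, and the $C_j$ are
disjoint. So $Z$ is embedded. Then $C_j^2=e\cdot C_j$, and
$2d(C_j)=(e-K)\cdot C_j\ge0$. \qed

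\section{Computing the invariants}\label{sec: computing}

In each case we compare the symplectic chamber with a chamber in which the
solutions are known.

\medskip
{\sc Proof of Theorem \ref{thm: main}(2):}
For large $k$, Lemma \ref{lem: polarized} and part (1) give
$\Gr=\SW^\omega$, and Lemma \ref{lem: opposite} gives $\SW^{-\omega}=0$.
Let $\zeta$ be a generic section of $H^+_0$. The homotopy
$(1-2u)\omega+u(1-u)\zeta$, $0\le u\le1$, vanishes exactly where
$u=\frac12$ and $\zeta=0$. Therefore
$\Obs(\omega,-\omega)=\pm\Eul(H^+_0)$, and Equation \ref{eqn: main}
follows from Theorem \ref{thm: wall}. \qed

\medskip
From now on $\X=X\times T$, with $\dim T=b^+-1>0$ and with constant
sections $x_i$. Metrics and perturbations that do not depend on $t$ all
lie in one chamber $\phi_0$, because $S^{b^+-1}$ is connected. The class
$\Obs(\omega,\phi_0)$ is $\pm w(T)$ times the generator of the top
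cohomology of $T$, so the integral in Theorem \ref{thm: wall} reduces to
one fiber $\pic_{t_0}$. On that fiber we may take the bundles $\LL_{x_i}$
to be topologically trivial. If $b^+=2\rho+1$, $b_1=2q$, and $n=d+\rho$,
we get
\begin{equation}\label{eqn: winding}
\SW=\SW^{\phi_0}\pm w(T)\int_{\pic_{t_0}}c_q(-V).
\end{equation}

\medskip
{\sc Proof of Theorem \ref{thm: winding}:}
Choose compatible almost complex structures $J_t$. Fix $t_0\in T$, taking
$\omega_{t_0}$ to be K\"ahler if possible. Let $X_0$ be a minimal model of
$(X,\omega_{t_0})$, taken in the complex sense in the K\"ahler case. Let
$K_0\in H^2(X;\znums)$ be the pullback of its canonical class. Since
$b^+>1$, we have $K_0^2\ge0$ \cite{Ta-SWGr}.

We first show that $K_0=0$. The canonical spin$^c$ structure of $\omega_t$
does not depend on $t$, up to isomorphism. Its twist by $K_0$ has
Seiberg-Witten invariant $\pm1$, by \cite{Ta-forms} applied to $X_0$ and
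the blowup formula \cite{FS}. By Theorem \ref{thm: compactness}, every
$J_t$ has a cycle of class $K_0$. If $K_0\ne0$, these cycles are not
empty, and so $K_0\cdot[\omega_t]>0$ for all $t$.

In that case the classes $[\omega_t]+sK_0$ have positive square for all
$s\ge0$. Let $a$ be any convex combination of $[\omega_t]$ and
$[\omega_{t_0}]$. Then
$$
(a+sK_0)^2\ge a^2+2s\min_{t\in T}K_0\cdot[\omega_t],
$$
which is positive for all such $a$ once $s$ is large. Thus
$t\mapsto[\omega_t]$ is homotopic in the positive cone to the constant map
$[\omega_{t_0}]+sK_0$, contrary to $w(T)\neq0$. This proves the first
assertion. In the K\"ahler case $p_g>0$, so $X_0$ is a $K3$ surface or a
complex torus.

Now assume that $b_1=0$ or that $X_0$ is a complex torus. Then
$b^+=2\rho+1$ is odd. We apply Equation \ref{eqn: winding} with $L$
trivial and $n=\rho$, and we evaluate its three terms.

The only cycle of class zero is the empty one, and it passes through no
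point. So $\SW=0$ by Theorem \ref{thm: compactness}.

If $b_1=0$, the integral of $c_q(-V)$ is $1$. If $X_0$ is a torus, $V$ is
the derived push-forward of the Poincar\'e bundle to the dual torus. This
is the class of a point, so the integral is again $1$.

It remains to find $\SW^{\phi_0}$. Define $m\in H^2(T;\rnums)$ by
$$
2m=c_1(K^{-1})|_{\{x\}\times T}.
$$
On every fiber, use the metric and Taubes's perturbation belonging to
$t_0$. By \cite{Ta-forms}, each fiber then has a unique solution, which is
irreducible and nondegenerate. So the moduli space is a copy of $T$. An
irreducible solution has no automorphisms, so the solutions over different
points of $T$ are isomorphic in a unique way. The universal bundle of
positive spinors at $x_i$ is therefore trivial over the moduli space. This
bundle is also $\mathbf L_i\oplus(\mathbf L_i\otimes K^{-1}_{x_i})$, and
hence $c_1(\mathbf L_i)=-m$. Equation \ref{eqn: winding} becomes
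\begin{equation}\label{eqn: w is m}
w(T)=\pm\int_Tm^\rho .
\end{equation}

Suppose that $X\neq X_0$, and let $E\subset X$ be an exceptional sphere.
On $E\times T$ we have $c_1(K^{-1})=u+2m$, where $u$ generates $H^2(E)$.
On $X\times T$ we have $c_1(K)^2=p_1(TX)+2\Eul(TX)$. This class is pulled
back from $H^4(X)$, so it vanishes on $E\times T$. The component of
$(u+2m)^2$ in $H^2(E)\otimes H^2(T)$ is $4um$, and so $m=0$. By Equation
\ref{eqn: w is m}, this contradicts $w(T)\ne0$. Hence $X=X_0$. \qed

\medskip
{\sc Proof of Theorem \ref{thm: isolating}:}
Part (2) follows from Theorem \ref{thm: winding}, so we turn to part (1).
By Kodaira vanishing, no line bundle of class $e$ has higher cohomology.
So the restriction of $V$ to $\pic_{t_0}$ is the vector bundle of
sections, and the space $\Div$ of effective divisors of class $e$ is its
projectivization. It is smooth and connected, of dimension
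$$
n=\chi(L)-1+q=d+p_g .
$$
The smooth curves form a non-empty Zariski open subset of $\Div$.

\begin{lemma}\label{lem: constant}
The multiplicity of the virtual cycle is the same integer $\mu$ for all
irreducible nodal curves of class $e$ with independent nodes.
\end{lemma}
\pf Let $C$ be such a curve, with $\delta\ge0$ nodes and normalization
$f$. The sequence
$0\to\mathcal O_X\to\mathcal O_X(C)\to\mathcal O_C(C)\to0$ gives
$H^1(\mathcal O_C(C))\cong H^2(\mathcal O_X)$. The normal bundle $N_f$
pushes forward to the subsheaf of sections of $\mathcal O_C(C)$ that
vanish at the nodes. Since the nodes are independent, the obstruction
space $H^1(N_f)$ is also isomorphic to $H^2(\mathcal O_X)$. Represent it
by a complex vector space $W$ of $(0,1)$-forms supported away from the
nodes. Then $\dim_{\cnums}W=p_g$.

Regard the inclusion of $C$ as a stable map. It has no automorphisms.
Consider the triples $(t,f',\eta)$ in which $t$ is near $t_0$, the map
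$f'$ is near this stable map, and $\bar\partial_{J_t}f'=\eta\in W$. By the
gluing theorem for stable maps (\cite{LT}, \cite[Appendix B]{Pa}), these
triples have a topological chart
$$
B\times Y,\qquad Y\subset\rnums^{2(n-\delta)}\times\cnums^\delta .
$$
Here $B$ is a ball about $t_0$ with coordinate $t$, the set $Y$ is a ball
about the origin, and $\cnums^\delta$ records the gluing parameters. The
map $\eta:B\times Y\to W$ is continuous.

Where all the gluing parameters vanish, $\eta$ is a Kuranishi map for
$\M_{g,e}(X,T)$ at $f$. This is because the branches of $C$ cross
transversely, so a map near $f$ determines the preimages of its nodes.
Where none of them vanishes, $\eta$ is a Kuranishi map for smooth curves.

The slice $\{t_0\}\times Y$ contains a neighborhood of $C$ in $\Div$, and
both have real dimension $2n$. By invariance of domain, we may shrink $Y$
so that the slice lies in $\Div$. Since $T$ isolates $L$, the zero set of
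$\eta$ is exactly this slice. The linearized equations at $t_0$ are
complex linear, so each stratum of the slice has its complex orientation.
The multiplicity of the virtual cycle at a point $y$ of either stratum is
therefore the degree of
$$
\eta(\,\cdot\,,y):\partial B\to W\smallsetminus\{0\}.
$$
This degree does not depend on $y$. So $C$ has the same multiplicity as
all smooth curves near it. The smooth curves form a connected set, and the
lemma follows. \qed

To find $\mu$, choose $n$ general points of $X$. Singular divisors form a
set of dimension less than $n$, so they do not pass through all the
points. By generic smoothness, the points cut out transversely a finite
number $\kappa$ of smooth curves in $\Div$. Each point condition is
numerically the hyperplane class of the projective bundle, so
$$
\kappa=\int_{\pic_{t_0}}c_q(-V).
$$
A complete family of distinct divisors of positive dimension covers $X$.
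Imposing the points one at a time, we see that $\kappa>0$.

These curves are connected, and $2d=L\cdot(L-K)>0$. So the family over $T$
is admissible. Near a smooth curve, the deformation problems for the curve
and for its inclusion map are the same, and hence $\Gr=\mu\kappa$.

On the other hand, $(K-e)\cdot[\omega_{t_0}]<0$. Apply Lemma
\ref{lem: opposite} at $t_0$, and use the resulting metric and
perturbation on every fiber. This shows that $\SW^{\phi_0}=0$. Theorem
\ref{thm: main}(1) and Equation \ref{eqn: winding} now give
$\mu\kappa=\pm w(T)\kappa$, and so $\mu=\pm w(T)$. \qed

\appendix
\section{Proof of Proposition \ref{prop: local}}\label{appendix}

The statement is local on $P$, so we work on a fixed manifold $X$ with a
fixed line bundle. A symplectic form and an auxiliary metric determine a
compatible almost complex structure by polar decomposition, and every
smooth family of almost K\"ahler structures arises in this way. Let $\A$
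be the set of triples $a=(\omega,\gamma,x)$ consisting of a symplectic
form, a metric, and $n$ points. We keep each point in a coordinate chart,
so that $\A$ is an open set in a Fr\'echet space.

Call $(a,C)$ a {\em rigid pair} if $C$ is an embedded cycle of class $e$
for $a$ that contains the $n$ points, its components satisfy $d(C_j)\ge0$,
and $\D_n$ is injective.

Fix a rigid pair. Let $F(a',s)=0$ be the system saying that the graph of
$s\in\Gamma(N)$ is pseudo-holomorphic for $a'$ and contains the points of
$a'$. Choose a complement $O$ to the image of $\D_n$. It is an oriented
vector space of dimension $2(n-d)$. By the implicit function theorem, for
$a'$ near $a$ there is a unique small $s(a')$ with $F(a',s(a'))\in O$. Put
$$
o(a')=F(a',s(a')).
$$
The map $o$ is $C^1$ with respect to a $C^k$ norm on $\A$. By Lemma
\ref{lem: graphs}, there are $\epsilon>0$ and a neighborhood of $a$ with
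the following property. For $a'$ in the neighborhood, a cycle through the
points at distance at most $\epsilon$ from $C$ exists if and only if
$o(a')=0$. In that case it is the graph of $s(a')$, and its distance from
$C$ is less than $\epsilon/2$.

A {\em transversal} at $(a,C)$ is a smooth germ
$b:(\rnums^{2(n-d)},0)\to(\A,a)$ such that $o\circ b$ has invertible
derivative at $0$. This is the same as a germ of a family for which
$(0,C)$ is regular. So $b$ has a sign $\sigma(b)$, which is the sign of
that derivative, and a multiplicity $\nu(b)$. We must show that they are
equal.

Both numbers are constant along a smooth path of transversals $b_u$, even
if the rigid pair moves with $u$. For $\sigma$ this is clear. For $\nu$,
fix $u_0$ and use the map $o$ of the pair at $u_0$. There is one ball on
which $o\circ b_u$ is injective for all $u$ near $u_0$. By Theorem
\ref{thm: compactness}, for large $r$ the region defined by this ball and
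by $\epsilon$ has no solutions on its boundary, for any such $u$. Its
Euler number is thus independent of $u$, and it equals $\nu(b_u)$.

\begin{lemma}\label{lem: ratio}
The ratio $\nu(b)/\sigma(b)$ depends only on the rigid pair. It takes the
same value on all sufficiently close rigid pairs.
\end{lemma}
\pf The germs $v\mapsto a+u^{-1}(b(uv)-a)$ deform $b$ to its linear part
through transversals. Let $b$ and $b'$ be linear transversals of the same
sign. After moving $b$ along a path in $GL^+_{2(n-d)}(\rnums)$, we may
assume that $o\circ b$ and $o\circ b'$ have the same derivative at $0$.
The straight line from $b$ to $b'$ then consists of transversals, and so
$\nu(b)=\nu(b')$. Reversing the orientation of the parameter space changes
the signs of both $\nu$ and $\sigma$. This proves the first statement.

Now let $(a',C')$ be a rigid pair close to $(a,C)$. The translate
$b+(a'-a)$ is a transversal at $(a',C')$, with the same sign as $b$. There
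is one ball on which $o\circ(b+u(a'-a))$ is injective and has no zero on
the boundary, for all $0\le u\le1$. By Theorem \ref{thm: compactness}
again, $b$ and its translate have the same multiplicity. \qed

\begin{lemma}\label{lem: generic}
After relabeling the points, every rigid pair is a limit of rigid pairs
for which Theorem \ref{thm: Taubes local} applies to $(J,x_1,\dots,x_d)$
and $C$.
\end{lemma}
\pf Injectivity of $\D_n$ is an open condition, so small changes of the
pair preserve rigidity. First move the points along $C$ until they are
distinct. Suppose that $C_j$ carries $n_j$ of them. The part of $\D_n$
belonging to $C_j$ is injective and has index $2(d(C_j)-n_j)$, so
$n_j\ge d(C_j)\ge0$. The components are disjoint, so $\sum d(C_j)=d$. We
select $d(C_j)$ of the points on each $C_j$ and label the selected points
$x_1,\dots,x_d$. Then $\D_d$ has index zero on each component.

Next we make $\D_d$ invertible by changing $J$ while keeping it fixed
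along $C$. An infinitesimal change of a compatible $J$ is a symmetric
anti-linear endomorphism $Q$ of $TX$. Its block $TC\to N$ can be any
anti-linear map. If $Q$ vanishes on $C$, then $D_C$ changes to first order
by a bundle map $S:N\to\Lambda^{0,1}\otimes N$ given by the normal
derivative of this block. Every real-linear $S$ arises in this way.

Suppose that $\D_d$ is not invertible on $C_j$. Take a non-zero element
$s$ of its kernel and a non-zero element $(\xi,v)$ of its cokernel, both
on $C_j$. Here $\xi$ pairs with $D_C$ and $v$ with the evaluations. The
points are distinct, so $\xi\neq0$. The zeros of $s$ are isolated, so
there is an $S$ with $\int\langle Ss,\xi\rangle\neq0$. This $S$ induces a
non-zero map from the kernel to the cokernel, and so a small perturbation
of $J$ in its direction lowers the dimension of the kernel. After finitely
many steps, $\D_d$ is invertible.

By the implicit function theorem, $C$ now deforms along with every small
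change of $(J,x_1,\dots,x_d)$. We move these data into the residual set of
Theorem \ref{thm: Taubes local}, and we move $x_{d+1},\dots,x_n$ slightly
to keep them on the curve. We may also assume that the class of every
embedded symplectic sphere $E$ of square $-1$ contains an embedded
$J$-holomorphic sphere, since this too is a residual condition \cite{MS}.
Such a sphere is a component of $C$ or else meets $C$ non-negatively.
Hence $e\cdot E\ge-1$, which is the remaining hypothesis. \qed

By the two lemmas, it is enough to treat one transversal at a pair of the
kind given by Lemma \ref{lem: generic}. For $i>d$, let $\Delta_i$ be a
small disc that meets $C$ only at $x_i$, transversely and positively. Let
$$
B=\Delta_{d+1}\times\dots\times\Delta_n .
$$
Define $b:B\to\A$ by letting the $i$th point move in $\Delta_i$ for $i>d$,
while $\omega$, $J$ and $x_1,\dots,x_d$ stay fixed.

We compute $\sigma(b)$. Since $\D_d$ is invertible, we may take
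$O=\bigoplus_{i>d}N_{x_i}$. Adding these evaluations to $\D_d$ tensors the
determinant line with that of a complex vector space, compatibly with the
homotopy to a complex-linear operator. So the orientation of $O$ is
$\sgn\D_d$ times its complex orientation. The derivative of $o\circ b$ is
minus the sum of the projections $T_{x_i}\Delta_i\to N_{x_i}$, and this
map is positive for the complex orientations. Hence $b$ is a transversal
and
$$
\sigma(b)=\sgn\D_d .
$$

We compute $\nu(b)$. Equation \ref{eqn: SW} and the first $d$ constraints
do not involve the parameter in $B$. By Theorem \ref{thm: Taubes local},
for large $r$ they have a single solution $(A,\alpha,\beta)$ within
$\epsilon$ of $C$. It is transverse and has sign $\sgn\D_d$. The Euler
number $\nu(b)$ is therefore $\sgn\D_d$ times the degree of the remaining
constraints
$$
(y_{d+1},\dots,y_n)\longmapsto
\big(\alpha(y_{d+1}),\dots,\alpha(y_n)\big)
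$$
on $B$. This degree is the product of the degrees of $\alpha$ on the
circles $\partial\Delta_i$. As $r\to\infty$ the solution converges to $C$.
So by Theorem \ref{thm: compactness}(3), each of these degrees equals
$\Delta_i\cdot C=1$ for large $r$. We conclude that
$$
\nu(b)=\sgn\D_d=\sigma(b),
$$
and the proposition follows. \qed

\end{document}
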